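\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ree}{Re}

\begin{document}

\title[On the growth of eigenvalue multiplicities]{On the Growth of Eigenvalue Multiplicities\\ on Surfaces and Planar Domains}
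\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in two dimensions the multiplicity of the $k$-th eigenvalue of the Laplacian can grow linearly in $k$. First, every conformal class on every compact surface contains a smooth metric whose $k$-th eigenvalue has multiplicity $\lfloor k/2\rfloor+2$. Secondly, there is a smooth planar domain whose $k$-th Dirichlet eigenvalue has multiplicity $k$. We also obtain linear growth for Schr\"odinger operators and for the Steklov problem. The constructions use a compression estimate, resembling those behind the instability results of \cite{BCR24}, in order to reduce a resonator, hidden behind many nested layers, to a single multipole. These multipoles are then arranged so that they do not interact. As a consequence, the linear upper bounds of Besson and Nadirashvili have the optimal order.
\end{abstract}

\maketitle

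\section{Introduction}
\label{sec:intro}

This article determines the order of growth, as $k\to\infty$, of the largest possible multiplicity of the $k$-th eigenvalue of the Laplacian in two dimensions. We first fix the setting. Throughout, $\Sigma$ is a smooth, compact, connected surface, which need not be orientable. If $\p\Sigma\neq\emptyset$, we fix either the Dirichlet or the Neumann condition. For a smooth metric $g$ and a smooth real potential $V$ we consider
\begin{align}
\label{eq:eigen}
(-\Delta_g+V)u=\lambda u\quad\text{in }\Sigma .
\end{align}
The eigenvalues $\lambda_1<\lambda_2\leq\lambda_3\leq\dots$ are repeated according to their multiplicity and are always labelled starting from one.

On a closed surface, nodal domain arguments due to Cheng, Besson and Nadirashvili \cite{Ch76,Be80,N87} give
\begin{align}
\label{eq:upper}
\mult(\lambda_k)\leq 2k+C_\Sigma ,
\end{align}
where $C_\Sigma$ depends neither on $g$ nor on $V$. On the sphere, and for the Dirichlet Laplacian on any smooth bounded planar domain, one has $\mult(\lambda_k)\leq 2k-1$. On the other hand, for a \emph{fixed} metric on a closed surface, the remainder estimate in Weyl's law yields $\mult(\lambda_k)=O(\sqrt k)$, which is the order attained by the round sphere. This leaves the following question.
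\begin{itemize}
\item[(Q)] If the metric, the potential or the planar domain may depend on $k$, is the linear order in \eqref{eq:upper} attained? Or is there a uniform bound $O(\sqrt k)$, or at least $o(k)$?
\end{itemize}

\subsection{The main results}
We show that the linear order is attained in each of these cases.

\subsubsection{The Laplace--Beltrami operator}
Our first result concerns \eqref{eq:eigen} with $V=0$.

\begin{theorem}
\label{thm:metric}
Let $k\geq2$. Every conformal class on $\Sigma$ contains a smooth metric $g$ such that the $k$-th eigenvalue of $-\Delta_g$ has multiplicity $\lfloor k/2\rfloor+2$. In particular, if $\Sigma$ is closed, then
\begin{align*}
\lfloor k/2\rfloor+2\leq\max_g\,\mult\big(\lambda_k(-\Delta_g)\big)\leq 2k+C_\Sigma .
\end{align*}
\end{theorem}

We briefly explain the difficulty and the strategy. Attaching $N$ identical resonators to a surface by thin necks produces a cluster of $N$ eigenvalues with labels of order $N$. To make them coincide, however, one has to solve about $N^2/2$ equations. The bound \eqref{eq:upper} shows that this can be impossible, however narrow the cluster is.

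Our first ingredient resembles the mechanism which Baers, Covi and R\"uland \cite{BCR24}, building on \cite{M01,KRS21}, use to prove instability for the fractional Calder\'on problem. An interior perturbation affects the Dirichlet-to-Neumann map only through a linear \emph{comparison operator}, which restricts unperturbed solutions to the interior. This operator factors through nested layers, and each layer improves the decay of its singular values. In \cite{BCR24} the resulting compression is an obstruction to stability. We use a similar compression, computed by Fourier series on an annulus, constructively. Behind many layers a whole surface becomes almost invisible. A resonator can be tuned to undo the compression in exactly one singular direction, so that it becomes almost indistinguishable from a single real multipole. In our setting conformal invariance makes the gain per layer explicit, as it is in \cite{M01}, and we rely on its exact value.

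The second ingredient is algebraic. The dipole fields
\begin{align}
\label{eq:dipoles}
u_j(z)=\Ree\frac{e^{i\pi/4}}{z-x_j},\qquad x_1,\dots,x_N\in\R,
\end{align}
do not interact: for $i\neq j$, the vector $\nabla u_j(x_i)$ is perpendicular to the axis of the $i$-th dipole. Thus all the equations are solved at once in the limiting model. Moreover, the products $u_iu_j$, $i\le j$, are linearly independent. Hence the errors left by the compression can be removed exactly by a small change of the background. For Theorem \ref{thm:metric} we use an analogous family of quadrupoles on the round sphere.

\subsubsection{Schr\"odinger operators and planar membranes}
If potentials or Dirichlet boundaries are available, the dipoles \eqref{eq:dipoles} themselves can be used, and the constant improves.

\begin{theorem}
\label{thm:membrane}
Let $k\geq2$. The relations
\begin{align*}
\lambda_{k-1}<\lambda_k=\lambda_{k+1}=\dots=\lambda_{2k-1}<\lambda_{2k}
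\end{align*}
hold for each of the following operators:
\begin{enumerate}[(i)]
\item $-\Delta_g+V$, where $g$ is any given smooth metric on $\Sigma$ and $V\in C^\infty(\Sigma)$ is suitably chosen;
\item the Dirichlet Laplacian on a suitable bounded, connected, smooth domain $\Omega\subset\R^2$.
\end{enumerate}
In particular, the largest multiplicity of the $k$-th Dirichlet eigenvalue of a smooth planar domain lies between $k$ and $2k-1$.
\end{theorem}

\subsubsection{The Steklov problem}
Finally, let $0=\sigma_1<\sigma_2\leq\dots$ be the numbers $\sigma$ for which a nonzero harmonic function in $\Omega$ satisfies $\p_\nu u=\sigma u$ on $\p\Omega$. Their multiplicities also obey upper bounds which are linear in $k$ \cite{KKP14,J16}.

\begin{theorem}
\label{thm:Steklov}
For every $k\geq2$ there is a bounded, connected, smooth domain $\Omega\subset\R^2$ for which $\sigma_k$ has multiplicity $\lfloor k/2\rfloor+2$.
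\end{theorem}

\begin{remark}
These results settle the order of growth, but not the optimal constant in front of $k$. Our planar domains are discs with finitely many circular holes, whose number depends on $k$. We make no claim about simply connected Euclidean domains.
\end{remark}

\subsection{Relation to the literature}
Cheng \cite{Ch76} bounded $\mult(\lambda_k)$ in terms of $k$ and the genus, and the linear bounds are due to Besson \cite{Be80} and Nadirashvili \cite{N87}. The refinements in \cite{HHN99,HMN99,Ber18,BH22} improve the additive constant but keep the term $2k$. The dependence on the genus, for low eigenvalues, is a different problem, for which we refer to \cite{CCdV88,S02,LM24}. In dimension at least three no bound in terms of $k$ and the topology exists \cite{CdV87}. To the best of our knowledge, (Q) has remained open, and the known examples on a fixed surface or in the plane have multiplicities of order at most $\sqrt k$.

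Besides the compression mechanism of \cite{M01,KRS21}, which also appears in \cite{BCR24}, we use several known ideas. The persistence of a multiple eigenvalue under a transversality condition goes back to Arnold and Colin de Verdi\`ere \cite{CdV87,CdV88}. Attaching spheres within a conformal class is standard, see \cite{CES03}. The approximation of potentials by small Dirichlet holes is classical \cite{RT75,CM82}, and its Steklov counterpart is due to \cite{GHL21}. That two dipoles decouple at a special angle is familiar from physics, where one speaks of the magic angle. Our contribution is to realize arbitrarily large non-interacting configurations exactly, at a cost of only one or two lower eigenvalues per resonator.

\subsection{Outline of the article}
Section \ref{sec:prelim} collects facts on quadratic forms and Dirichlet-to-Neumann maps. In Section \ref{sec:surfaces} we analyse the limiting model and deduce Theorems \ref{thm:metric} and \ref{thm:membrane}(i) from an approximation result. That result is proved in Section \ref{sec:compression} by means of compression estimates. Planar domains are treated in Section \ref{sec:planar}. An elementary averaging estimate is recorded in the appendix.

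\section{Preliminaries}
\label{sec:prelim}

All function spaces below are real.

\subsection{Index and nullity}
We call a bounded symmetric bilinear form $q$ on a Hilbert space $H$ \emph{admissible} if it is the sum of a coercive and a compact form. We identify $q$ with an operator $H\to H^*$ and write $q(u)=q(u,u)$. The \emph{nullity} $\nul q=\dim\ker q$ is finite. So is the \emph{index} $\ind q$, the largest dimension of a subspace on which $q$ is negative definite. The sum $\ind q+\nul q$ is the largest dimension of a subspace on which $q\leq0$. We call $q$ \emph{nondegenerate} if $\nul q=0$, that is, if $q$ is invertible. Admissibility, nondegeneracy and the index of a nondegenerate form persist under perturbations of small norm.

\begin{lemma}
\label{lem:Schur}
Let $q$ be admissible on $H=H_1\oplus H_2$, with blocks $q_{ij}$, and let $q_{22}$ be nondegenerate. Set $S(q):=q_{11}-q_{12}q_{22}^{-1}q_{21}$. Then
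\begin{align*}
\ind q=\ind q_{22}+\ind S(q),\qquad \ker q=\{u-q_{22}^{-1}q_{21}u:\ u\in\ker S(q)\}.
\end{align*}
\end{lemma}

\begin{proof}
For $u\in H_1$ and $v\in H_2$ one has $q(u+v)=S(q)(u)+q_{22}(v+q_{22}^{-1}q_{21}u)$.
\end{proof}

We refer to the passage from $q$ to $S(q)$ as \emph{eliminating} $H_2$.

\subsection{Densities}
\label{ssec:densities}
Let $M$ be a compact surface with a conformal class $[g]$. A \emph{density} is a signed measure $\mu=\rho\,dA_g$ with $\rho\in L^\infty(M)$. It is called smooth or positive if $\rho$ is. The form
\begin{align*}
Q_\mu(u)=Q_\mu(u;M):=\int_M|\nabla u|^2\,dA_g-\int_Mu^2\,d\mu
\end{align*}
is admissible on $H^1(M)$, and on the subspaces defined by Dirichlet conditions. It depends only on $[g]$ and $\mu$. Since $H^1\subset L^4$, it is norm continuous as a function of $\rho\in L^2$.

The numbers $\ind Q_\mu$ and $\nul Q_\mu$ count the negative and the zero eigenvalues of $-\Delta_g-\rho$. If $\mu$ is smooth and positive, they also count the eigenvalues of $-\Delta_{\rho g}$ which are smaller than one and equal to one, respectively.

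\subsection{Plugs and their Dirichlet-to-Neumann maps}
Let $Y:=H^{1/2}(\Sp^1)$, with the duality pairing extending $\langle f,\tilde f\rangle=\int_0^{2\pi}f\tilde f\,d\theta$. Let $|D|:Y\to Y^*$ be the Fourier multiplier with symbol $|n|$.

\begin{definition}
A \emph{plug} is a compact connected surface $X$ with a conformal class, a density $\mu$ and a distinguished boundary circle $\Gamma$. A neighbourhood of $\Gamma$ is conformally identified with an annulus $\{r_1<|z|\leq r_2\}$, and $\Gamma=\{|z|=r_2\}$ is parametrized by $\theta=\arg z$. Any other boundary components carry the Dirichlet or the Neumann condition.

The plug is \emph{nondegenerate} if the restriction of $Q_\mu$ to $\{u|_\Gamma=0\}$ is nondegenerate. We denote the index of this restriction by $\ind X$. Eliminating $\{u|_\Gamma=0\}$ yields the \emph{Dirichlet-to-Neumann map} $\Lambda_X:Y\to Y^*$.
\end{definition}

Thus $\langle\Lambda_Xf,f\rangle=Q_\mu(u_f)$ and $\Lambda_Xf=r\p_ru_f|_\Gamma$, where $u_f$ is the solution with trace $f$. A round disc with zero density has $\Lambda_X=|D|$. For a round disc with any density, $\Lambda_X-|D|$ is compact. Indeed, $\langle(\Lambda_X-|D|)f,\tilde f\rangle=-\int u_f v\,d\mu$, where $v$ is the harmonic extension of $\tilde f$.

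Suppose that $M$ is obtained from a surface $M_0$ by gluing in nondegenerate plugs $X_i$ along boundary circles $\Gamma_i$. On $M_0$ consider the form
\begin{align*}
q(u):=Q_\mu(u;M_0)+\sum_i\langle\Lambda_{X_i}u,u\rangle_{\Gamma_i}.
\end{align*}
By Lemma \ref{lem:Schur}, restriction to $M_0$ maps $\ker Q_\mu$ bijectively onto $\ker q$, and
\begin{align}
\label{eq:gluing}
\ind Q_\mu=\ind q+\sum_i\ind X_i .
\end{align}

\subsection{Additional notation}
The open unit disc is denoted by $\DD$, and $\Sym(E)$ is the space of symmetric bilinear forms on $E$. The expression $\langle\Lambda u,u\rangle_\Gamma$ refers to the trace of $u$ on the circle $\Gamma$, viewed as a function of the angle. Norms of Dirichlet-to-Neumann maps are operator norms from $Y$ to $Y^*$. The symbols $\lesssim$ and $O(\cdot)$ hide constants which are independent of the small parameter under consideration.

\section{High multiplicities for metrics and potentials}
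\label{sec:surfaces}

We treat dipoles ($\ell=1$) and quadrupoles ($\ell=2$) simultaneously. All our theorems will follow from the next statement.

\begin{proposition}
\label{prop:main}
Let $\ell\in\{1,2\}$, let $N\geq0$ be an integer, and fix a conformal class on $\Sigma$. There is a smooth density $\mu$ on $\Sigma$, positive if $\ell=2$, such that
\begin{align*}
\ind Q_\mu=\ell N+\ell-1,\qquad \nul Q_\mu=N+2\ell-1 .
\end{align*}
Moreover, there is a linear space $W$ of smooth densities such that the map which sends $w\in W$ to the form $(u,v)\mapsto\int uv\,dw$ is a bijection from $W$ onto $\Sym(\ker Q_\mu)$.
\end{proposition}

\subsection{The general perturbation framework}
The following version of the stability principle from \cite{CdV88} turns approximate multiplicities into exact ones.

\begin{lemma}
\label{lem:stability}
Let $q_0$ be an admissible form on $H$ with kernel $E$. Let $L$ be a linear map from a finite-dimensional normed space $W$ into the bounded symmetric forms on $H$, and assume that $L_E:w\mapsto L(w)|_E$ is a bijection onto $\Sym(E)$. Then the following holds for all sufficiently small $a>0$. If $(\tilde q_w)_{|w|\leq a}$ is a norm continuous family of symmetric forms with
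\begin{align*}
\|\tilde q_w-q_0-L(w)\|\leq a^2\quad\text{for }|w|\leq a,
\end{align*}
then for some $|w|\leq a$ the form $\tilde q_w$ has the same index and nullity as $q_0$. Its kernel is the graph of a linear map $E\to E^\perp$ of norm $O(a)$.
\end{lemma}

\begin{proof}
Decompose $H=E\oplus E^\perp$. For small $a$, the restriction of $\tilde q_w$ to $E^\perp$ has index $\ind q_0$ and a uniformly bounded inverse. The off-diagonal blocks are $O(a)$. Eliminating $E^\perp$ therefore gives $S(\tilde q_w)=L_Ew+O(a^2)$. Hence the continuous map $w\mapsto w-L_E^{-1}S(\tilde q_w)$ sends the ball $\{|w|\leq a\}$ into itself. By Brouwer's theorem it has a fixed point. There $S(\tilde q_w)=0$, and Lemma \ref{lem:Schur} gives the claim.
\end{proof}

\subsection{A model with non-interacting multipoles}
\label{ssec:model}
On $\Sp^2=\CC\cup\{\infty\}$ let $dA=4(1+|z|^2)^{-2}dx\,dy$ be the round area measure, and set
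\begin{align*}
\mu_*:=\ell(\ell-1)\,dA .
\end{align*}
The form $Q_{\mu_*}$ has index $\ell-1$. Its kernel $E_0$ consists of the spherical harmonics of degree $\ell-1$ and has dimension $2\ell-1$.

Fix distinct points $x_0,x_1,\dots,x_N\in\R$. Near $x_i$ we use the coordinate
\begin{align*}
\zeta_i=\frac{z-x_i}{1+x_iz}=re^{i\theta}.
\end{align*}
It arises from a rotation of the sphere which preserves the real circle. Fix $r_0\in(0,1)$ such that the caps $U_i:=\{|\zeta_i|<r_0\}$ have disjoint closures, and let $M_0:=\Sp^2\setminus\bigcup_{i=0}^NU_i$. A hemisphere has first Dirichlet eigenvalue $2$, so each cap with the density $\mu_*$ is a nondegenerate plug of index zero. Its Dirichlet-to-Neumann map $\Lambda_\circ$ is a Fourier multiplier with even symbol.

Define
\begin{align*}
e(\theta):=\cos\Big(\ell\theta-\frac\pi4\Big),\qquad Pf:=\frac1\pi\langle f,e\rangle e,\qquad
p(r):=\begin{cases}r^{-1}&\text{if }\ell=1,\\ r^{-2}+2(1+r^2)^{-1}&\text{if }\ell=2.\end{cases}
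\end{align*}
The function $p$ is positive, and $p'<0$. We will see in \eqref{eq:modes} that $p(r)e(\theta)$ is a singular solution of the equation associated with $\mu_*$. A cap containing an ideal multipole is described by the operator
\begin{align}
\label{eq:ideal}
\Lambda_\bullet:=\Lambda_\circ(1-P)+\frac{r_0p'(r_0)}{p(r_0)}P .
\end{align}
Our model is the following admissible form on $H^1(M_0)$:
\begin{align*}
q_*(u):=Q_{\mu_*}(u;M_0)+\langle\Lambda_\circ u,u\rangle_{\p U_0}+\sum_{i=1}^N\langle\Lambda_\bullet u,u\rangle_{\p U_i}.
\end{align*}

\begin{proposition}
\label{prop:model}
We have $\ind q_*=\ell-1$ and $\nul q_*=N+2\ell-1$. There is a linear space $W$ of smooth densities, supported in the interior of $M_0$, which is mapped bijectively onto $\Sym(\ker q_*)$ by $w\mapsto\int uv\,dw$.
\end{proposition}

\begin{proof}
\emph{Step 1: Singular solutions.}
For a meromorphic function $f$ we set
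\begin{align*}
\mathcal Mf:=\Ree f\quad\text{if }\ell=1,\qquad \mathcal Mf:=\Ree\Big(f'-\frac{2\bar z}{1+|z|^2}f\Big)\quad\text{if }\ell=2 .
\end{align*}
Away from the poles, $u=\mathcal Mf$ solves
\begin{align}
\label{eq:background}
-\Delta_{\Sp^2}u=\ell(\ell-1)u .
\end{align}
For $\ell=1$ this is clear. For $\ell=2$ it is a classical formula, which we verify. The function $\varphi=-2\log(1+|z|^2)$ satisfies $\varphi_{z\bar z}=-2\exp(\varphi)$. Thus $v=f'+\varphi_zf$ satisfies $v_{\bar z}=-2\exp(\varphi)f$ and $v_{z\bar z}=-2\exp(\varphi)v$, which is \eqref{eq:background}.

For $\ell=2$, the function $2\mathcal Mf$ is the divergence, in the round metric, of the vector field whose components are the real and imaginary parts of $f$. Hence $\mathcal M$ is given by the same formula in each coordinate $\zeta_i$, provided that $f$ is transformed as a function if $\ell=1$ and as a vector field if $\ell=2$.

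Let $\omega:=e^{i\pi/4}$ and
\begin{align*}
f_j(z):=\frac{\omega}{z-x_j},\qquad u_j:=\mathcal Mf_j,\qquad j=1,\dots,N .
\end{align*}
In both interpretations the only pole of $f_j$ on $\Sp^2$ is $x_j$. So $u_j$ is a real analytic solution of \eqref{eq:background} on $\Sp^2\setminus\{x_j\}$.

\emph{Step 2: Absence of interactions.}
The change of coordinates from $z$ to $\zeta=\zeta_i$ has real coefficients. On $\overline{U_i}$ the transform of $f_j$ therefore has the Laurent expansion
\begin{align*}
\omega\sum_{n\geq-1}c_n\zeta^n\qquad\text{with all }c_n\in\R,
\end{align*}
where $c_{-1}\neq0$ if and only if $i=j$. We compute
\begin{align}
\label{eq:modes}
\mathcal M(\omega\zeta^n)=\begin{cases}r^n\cos(n\theta+\frac\pi4)&\text{if }\ell=1,\\[2pt] \big(n-\frac{2r^2}{1+r^2}\big)r^{n-1}\cos\big((n-1)\theta+\frac\pi4\big)&\text{if }\ell=2.\end{cases}
\end{align}
For $n=-1$ this equals $\pm p(r)e(\theta)$. For $n\geq0$ the angular factor is $\cos(m\theta+\frac\pi4)$ with $m>-\ell$. This factor is orthogonal to $e$. Indeed, this is obvious for $m\neq\ell$, and for $m=\ell$ we have
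\begin{align*}
\int_0^{2\pi}\cos\Big(\ell\theta+\frac\pi4\Big)\cos\Big(\ell\theta-\frac\pi4\Big)d\theta=\pi\cos\frac\pi2=0 .
\end{align*}
In every coordinate $\zeta_i$, the elements of $E_0$ contain only angular frequencies smaller than $\ell$.

Let $E:=E_0\oplus\operatorname{span}\{u_1,\dots,u_N\}$. The singularities are distinct, so $\dim E=N+2\ell-1$. By analyticity, restriction to $M_0$ is injective on $E$. We have shown that on $\overline{U_i}$, $i\geq1$, every $u\in E$ has the form
\begin{align*}
u=c\,p(r)e(\theta)+v,
\end{align*}
where $v$ is a smooth solution of \eqref{eq:background} with $Pv(r,\cdot)=0$. By \eqref{eq:ideal}, it follows that $r\p_ru=\Lambda_\bullet u$ on $\p U_i$. Since $u$ is smooth in $U_0$, we also have $r\p_ru=\Lambda_\circ u$ on $\p U_0$. Green's formula now gives $E\subset\ker q_*$.

\emph{Step 3: Index and nullity.}
Let $q_\circ$ be defined like $q_*$, but with $\Lambda_\circ$ on all circles. By \eqref{eq:gluing} and the statement preceding it, $\ind q_\circ=\ell-1$ and $\nul q_\circ=2\ell-1$. By \eqref{eq:modes}, the regular solution of frequency $\ell$ has the radial factor $r$ if $\ell=1$, and $r^2+2r^2/(1+r^2)$ if $\ell=2$. These factors increase, whereas $p$ decreases. Hence $\Lambda_\circ-\Lambda_\bullet$ is a positive multiple of $P$. So $q_*\leq q_\circ$, with equality on a subspace of codimension $N$. This implies
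\begin{align*}
\ind q_*\geq\ell-1,\qquad\ind q_*+\nul q_*\leq(\ell-1)+(2\ell-1)+N .
\end{align*}
Together with Step 2, we obtain $\ind q_*=\ell-1$ and $\ker q_*=E$.

\emph{Step 4: Independence of the products.}
Complete $u_1,\dots,u_N$ to a basis $(u_\alpha)$ of $E$ by a basis of $E_0$. Suppose that $\sum c_{\alpha\beta}u_\alpha u_\beta$ vanishes on a nonempty open set, where $(c_{\alpha\beta})$ is symmetric. By analyticity it vanishes on $\Sp^2\setminus\{x_1,\dots,x_N\}$. Fix $i\in\{1,\dots,N\}$ and let $v:=\sum_{\beta\neq i}c_{i\beta}u_\beta$. Both $v$ and $c_{ii}u_i^2+2u_iv$ extend smoothly across $x_i$. Since
\begin{align*}
u_i=c\,r^{-\ell}e(\theta)+O(1)\qquad\text{with }c\neq0,
\end{align*}
we first obtain $c_{ii}=0$. Thus $u_iv$ is smooth near $x_i$.

Assume that $v\not\equiv0$. As $v$ is an analytic solution of \eqref{eq:background}, its leading Taylor term is a nonzero harmonic polynomial $b\,r^d\cos(d\theta+\theta_0)$. Hence
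\begin{align*}
u_iv=bc\,r^{d-\ell}e(\theta)\cos(d\theta+\theta_0)+O(r^{d-\ell+1}).
\end{align*}
By smoothness, $d\geq\ell$ and the first term is a homogeneous polynomial of degree $d-\ell$. This is impossible, because it contains the angular frequency $d+\ell$. So $v\equiv0$, and $c_{i\beta}=0$ for all $\beta$.

What remains is a quadratic relation within $E_0$. For $\ell=1$ it is trivial, since $E_0$ consists of the constants. For $\ell=2$ it is trivial, since a homogeneous quadratic polynomial on $\R^3$ which vanishes on $\Sp^2$ is zero. Thus the products $u_\alpha u_\beta$, $\alpha\leq\beta$, are linearly independent on every nonempty open set.

Finally, let $\chi\geq0$ be a nonzero smooth function supported in the interior of $M_0$, and let $W$ be spanned by the densities $\chi u_\alpha u_\beta\,dA$. The Gram matrix of the products in $L^2(\chi\,dA)$ is invertible. This is the claimed bijectivity.
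\end{proof}

\subsection{From the model to smooth densities}
It remains to approximate $\Lambda_\bullet$ by a genuine plug of small index, and to hide the surface $\Sigma$ in the cap $U_0$.

\begin{proposition}
\label{prop:plugs}
For every $\eta>0$ there are nondegenerate plugs $X_\bullet$ and $X_\circ$ with the following properties.
\begin{enumerate}[(i)]
\item $X_\bullet$ is the round disc $\{|\zeta|\leq r_0\}$, and we have $\ind X_\bullet=\ell$ and $\|\Lambda_{X_\bullet}-\Lambda_\bullet\|<\eta$.
\item $X_\circ=\Sigma\setminus\{|\xi|<1\}$ for a conformal chart $\xi$ around an interior point of $\Sigma$, with the collar coordinate $\zeta=r_0/\xi$. We have $\ind X_\circ=0$ and $\|\Lambda_{X_\circ}-\Lambda_\circ\|<\eta$.
\item Both densities are smooth, they agree with $\mu_*$ near $\{|\zeta|=r_0\}$, and they are positive if $\ell=2$.
\end{enumerate}
\end{proposition}

This proposition is proved in Section \ref{sec:compression}. We first derive its consequences.

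\begin{proof}[Proof of Proposition \ref{prop:main}]
Glue $X_\circ$ to $M_0$ along $\p U_0$, and a copy of $X_\bullet$ along each of $\p U_1,\dots,\p U_N$. The union of $M_0$ and the copies of $X_\bullet$ is conformally the disc $\{|\zeta_0|\geq r_0\}\subset\Sp^2$. In the coordinate $\xi=r_0/\zeta_0$ it fills exactly the disc removed from $\Sigma$. The glued surface is therefore $\Sigma$, with the prescribed conformal class.

Let $W$ be as in Proposition \ref{prop:model}. For $w\in W$, equip $M_0$ with the density $\mu_*+w$ and the plugs with their own densities. This defines a smooth density on $\Sigma$, which is positive if $\ell=2$ and $w$ is small. The corresponding form $\tilde q_w$ on $H^1(M_0)$ depends continuously on $w$. By the trace theorem,
\begin{align*}
\|\tilde q_w-q_*-L(w)\|\lesssim\eta,\qquad\text{where }L(w)(u,v):=-\int uv\,dw .
\end{align*}
We first choose $a$ small, and then $\eta$ so small that the left hand side is at most $a^2$. Lemma \ref{lem:stability} provides $|w|\leq a$ for which $\tilde q_w$ has index $\ell-1$ and nullity $N+2\ell-1$. By \eqref{eq:gluing}, the resulting density $\mu$ has the claimed index and nullity.

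The restriction of $\ker Q_\mu$ to $M_0$ is a graph of norm $O(a)$ over $\ker q_*$. Under this identification the maps $W\to\Sym(\ker Q_\mu)$ and $W\to\Sym(\ker q_*)$ differ by $O(a)$. The second one is bijective, and so is the first one if $a$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Let $g_0$ belong to the given conformal class. Apply Proposition \ref{prop:main} with $\ell=2$ and $N=\lfloor k/2\rfloor-1$, write $\mu=\rho\,dA_{g_0}$, and set $g:=\rho g_0$. By Section \ref{ssec:densities}, the eigenvalues of $-\Delta_g$ satisfy
\begin{align*}
\lambda_{2N+1}<1=\lambda_{2N+2}=\dots=\lambda_{3N+4}<\lambda_{3N+5}.
\end{align*}
Since $k\in\{2N+2,2N+3\}$, the multiplicity of $\lambda_k$ is $N+3=\lfloor k/2\rfloor+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:membrane}(i)]
Apply Proposition \ref{prop:main} with $\ell=1$ and $N=k-1$, and define $V$ by $\mu=-V\,dA_g$. Then $-\Delta_g+V$ has $k-1$ negative eigenvalues and a kernel of dimension $k$.
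\end{proof}

\begin{remark}
For $\ell=1$ the background density vanishes, so the correction $w$ may destroy positivity. This is why Theorem \ref{thm:metric} uses quadrupoles.
\end{remark}

\section{Compression and resonance}
\label{sec:compression}

The goal of this section is the proof of Proposition \ref{prop:plugs}.

\subsection{The comparison operator}
For $0<\eps\leq\frac12$ we define
\begin{align*}
A=A_\eps:Y\to Y,\qquad f\mapsto u_0|_{\{|z|=\eps\}},
\end{align*}
where $u_0$ is the harmonic extension of $f$ to $\DD$. This operator factors through nested discs, $A_{\eps\eps'}=A_\eps A_{\eps'}$, and each dyadic layer damps the frequency $n$ by $2^{-|n|}$. Its symbol is $\eps^{|n|}$, so its singular values are $1,\eps,\eps,\eps^2,\eps^2,\dots$.

Let $B=B_\eps:Y\to Y^*$ be the multiplier with the symbol
\begin{align*}
B(n):=\frac{2|n|}{1-\eps^{2|n|}}\quad(n\neq0),\qquad B(0):=\frac1{|\log\eps|},
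\end{align*}
and set $R:=ABA=B-2|D|$. From the symbols we read off that
\begin{align}
\label{eq:small}
\|R\|+\|AB\|\lesssim|\log\eps|^{-1}.
\end{align}
If $f$ contains only frequencies $|n|\geq j\geq1$, then
\begin{align}
\label{eq:high}
\|ABf\|_{Y^*}\lesssim\eps^j\|f\|_Y,\qquad\|Rf\|_{Y^*}\lesssim\eps^{2j}\|f\|_Y .
\end{align}

The next lemma shows that whatever lies inside $\{|z|<\eps\}$ is seen from the unit circle only through $A$.

\begin{lemma}
\label{lem:factor}
Let $\Lambda:Y\to Y^*$ be bounded and symmetric, and assume that $T_\eps:=\Lambda+|D|+R$ is admissible and nondegenerate. On the annulus $Z_\eps:=\{\eps\leq|z|\leq1\}$ consider the form
\begin{align*}
\int_{Z_\eps}|\nabla u|^2+\langle\Lambda u,u\rangle_{\{|z|=\eps\}} .
\end{align*}
Its restriction to the functions vanishing on $\{|z|=1\}$ is nondegenerate and has index $\ind T_\eps$. Eliminating these functions yields the operator
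\begin{align}
\label{eq:factor}
\Lambda^\eps=|D|+A\big(B-BT_\eps^{-1}B\big)A .
\end{align}
\end{lemma}

\begin{proof}
The form is coercive on $H^1_0(Z_\eps)$, and we eliminate this space first. Let $u$ be harmonic, with outer trace $f$ and inner trace $\tilde f$. For a single $L^2$-normalized real Fourier mode of frequency $n\neq0$, with $b=\eps^{|n|}$, the Dirichlet energy is
\begin{align*}
|n|\frac{1+b^2}{1-b^2}\big(f_n^2+\tilde f_n^2\big)-\frac{4|n|b}{1-b^2}f_n\tilde f_n .
\end{align*}
For $n=0$ it is $(f_0-\tilde f_0)^2/|\log\eps|$. Hence the form equals
\begin{align}
\label{eq:annulus}
\langle(|D|+R)f,f\rangle-2\langle BAf,\tilde f\rangle+\langle T_\eps\tilde f,\tilde f\rangle .
\end{align}
Now eliminate $\tilde f$ by Lemma \ref{lem:Schur}.
\end{proof}

For a nondegenerate plug $X$, let $X^\eps$ be the plug obtained by attaching the annulus $Z_\eps$, with zero density, along its inner circle. If Lemma \ref{lem:factor} applies to $\Lambda=\Lambda_X$, then $X^\eps$ is nondegenerate and
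\begin{align}
\label{eq:neck}
\ind X^\eps=\ind X+\ind T_\eps,\qquad\Lambda_{X^\eps}=\Lambda^\eps .
\end{align}

\begin{lemma}
\label{lem:hide}
Let $X$ be any plug with zero density. Then $X^\eps$ is nondegenerate of index zero, and
\begin{align*}
|\langle(\Lambda_{X^\eps}-|D|)f,f\rangle|\leq\langle BAf,Af\rangle\lesssim|\log\eps|^{-1}\|f\|_Y^2 .
\end{align*}
\end{lemma}

\begin{proof}
The plug $X$ is nondegenerate of index zero, and $\Lambda_X\geq0$. Hence $T_\eps\geq B-|D|\geq\frac12B$ is coercive, and $0\leq BT_\eps^{-1}B\leq2B$. The claim follows from \eqref{eq:factor}, \eqref{eq:neck} and \eqref{eq:small}.
\end{proof}

\subsection{A resonator with one visible channel}
We next construct a plug for which $T_\eps^{-1}$ is large in exactly one direction.

\begin{lemma}
\label{lem:resonator}
There is a smooth density $\nu\geq0$ on $\Sp^2$, vanishing near $\infty$, such that $\ind Q_\nu=\ell$ and $\ker Q_\nu=\R\Psi$, where $\Psi=\log|1-z^{-\ell}|$ near $\infty$.
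\end{lemma}

\begin{proof}
Let $\phi:=\log|1-z^{-\ell}|$. This function is harmonic on $\Sp^2$ except at $0$ and at the $\ell$-th roots of unity, where $|\phi|\to\infty$. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For $\tau\geq1$, let $F$ be the odd function with $F'(t)=\chi(|t|-\tau)$. Set
\begin{align*}
\Psi:=F(\phi),\qquad\nu:=-\frac{F''(\phi)}{F(\phi)}|\nabla\phi|^2dx\,dy ,
\end{align*}
where $\nu:=0$ outside the set $\mathcal C:=\{\tau\leq|\phi|\leq\tau+1\}$. Both $\Psi$ and $\nu$ are smooth, $\Psi\in\ker Q_\nu$, and
\begin{align*}
0\leq\nu\leq\tau^{-1}\|\chi'\|_{L^\infty}|\nabla\phi|^2dx\,dy .
\end{align*}
Since $\phi(\infty)=0$, we have $\nu=0$ and $\Psi=\phi$ near $\infty$.

The map $z\mapsto1-z^{-\ell}$ has no critical values other than $1$ and $\infty$. In the metric $|\nabla\phi|^2|dz|^2$, the set $\mathcal C$ thus consists of $\ell+1$ flat cylinders of length one. One of them has circumference $2\pi\ell$, and the others have circumference $2\pi$. If $u$ has mean zero on each cylinder, Poincar\'e's inequality gives
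\begin{align*}
\int u^2\,d\nu\leq C\tau^{-1}\int|\nabla u|^2
\end{align*}
with $C$ independent of $\tau$. Fix $\tau>C$. Then $Q_\nu$ is positive definite on a subspace of codimension $\ell+1$, so that $\ind Q_\nu+\nul Q_\nu\leq\ell+1$.

The function $\Psi$ has $\ell+1$ nodal domains. They are the star-shaped set $G_0=\{\Ree z^\ell<\frac12\}$ and the components $G_1,\dots,G_\ell$ of $\{\Ree z^\ell>\frac12\}$. The form $Q_\nu$ vanishes identically on the span $\mathcal N$ of the functions $\Psi1_{G_j}$, and hence on $\mathcal N+\ker Q_\nu$. Since $\dim\mathcal N=\ell+1$, it follows that $\ind Q_\nu+\nul Q_\nu=\ell+1$ and that $\ker Q_\nu\subset\mathcal N$.

Elements of the kernel are smooth. Each $G_j$, $j\geq1$, borders on $G_0$ along an arc on which $\nabla\Psi\neq0$. So a smooth element of $\mathcal N$ is a multiple of $\Psi$. Thus $\nul Q_\nu=1$ and $\ind Q_\nu=\ell$.
\end{proof}

\begin{proposition}
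\label{prop:channel}
Let $\beta>0$. There are nondegenerate plugs of index $\ell$, each of which is a round disc with a nonnegative density, whose Dirichlet-to-Neumann maps converge in norm to $|D|-\beta P$.
\end{proposition}

\begin{proof}
\emph{Step 1: The resonant direction.}
Let $X$ be a disc $\{|z|\leq r_1\}$, with the density $\nu$ from Lemma \ref{lem:resonator}. We take $r_1>1$ so large that $\nu=0$ and $\Psi=\log|1-z^{-\ell}|$ for $|z|\geq r_1$. Consider the Dirichlet eigenvalues of the Schr\"odinger operator associated with $Q_\nu$ on $X$. They decrease strictly in $r_1$, and at most $\ell+1$ of them can be nonpositive. We may therefore choose $r_1$ such that $X$ is nondegenerate.

The complementary disc carries no density. So Lemma \ref{lem:Schur} shows that the admissible form $T:=\Lambda_X+|D|$ satisfies
\begin{align}
\label{eq:T}
\ind X+\ind T=\ell,\qquad\ker T=\R\psi,\qquad\text{where }\psi:=\Psi|_{\p X}.
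\end{align}
For $|z|\geq r_1$ we have $\Psi=-\Ree\sum_{j\geq1}z^{-\ell j}/j$. After rotating the plug and multiplying $\Psi$ by a constant, we may thus assume that $\psi-e$ contains only frequencies larger than $\ell$. By \eqref{eq:high}, as $\eps\to0$,
\begin{align}
\label{eq:psi}
\eps^{-\ell}AB\psi\to2\ell e\ \text{ in }Y^*,\qquad\|R\psi\|_{Y^*}\lesssim\eps^{2\ell},\qquad\eps^{-2\ell}\langle R\psi,\psi\rangle\to2\pi\ell .
\end{align}

\emph{Step 2: Detuning.}
Let $X_s$ be the same disc with the density $(1+s)\nu$. For small $|s|$ it is nondegenerate with index $\ind X$. Moreover, $\Lambda_{X_s}=\Lambda_X+s\Lambda'+O(s^2)$ in norm, where
\begin{align*}
\langle\Lambda'\psi,\psi\rangle=-\int\Psi^2d\nu=-\int_{\Sp^2}|\nabla\Psi|^2<0 .
\end{align*}
Set $\kappa:=4\pi\ell^2/\beta>0$. Choose $t\in\R$ with $2\pi\ell+t\langle\Lambda'\psi,\psi\rangle=\kappa$, and let $s:=t\eps^{2\ell}$. By \eqref{eq:small} and \eqref{eq:psi}, the operator $T_\eps:=\Lambda_{X_s}+|D|+R$ satisfies
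\begin{align}
\label{eq:Teps}
\|T_\eps-T\|\to0,\qquad\|T_\eps\psi\|_{Y^*}\lesssim\eps^{2\ell},\qquad\eps^{-2\ell}\langle T_\eps\psi,\psi\rangle\to\kappa .
\end{align}

\emph{Step 3: Conclusion.}
Write $Y=\R\psi\oplus Y'$ with a closed complement $Y'$. The form $T$ is nondegenerate on $Y'$, with index $\ind T$. Define $J:Y\to Y$ by $J(c\psi+v):=\eps^{-\ell}c\psi+v$ for $v\in Y'$. By \eqref{eq:Teps}, the off-diagonal blocks of $J^*T_\eps J$ are $O(\eps^\ell)$, and $J^*T_\eps J$ converges in norm to the form
\begin{align*}
c\psi+v\mapsto\kappa c^2+\langle Tv,v\rangle .
\end{align*}
This form is nondegenerate with index $\ind T$. Hence so is $T_\eps$ for small $\eps$. By \eqref{eq:neck} and \eqref{eq:T}, the plug $(X_s)^\eps$ is nondegenerate of index $\ell$.

By \eqref{eq:small} and \eqref{eq:psi}, the operator $ABJ$ converges in norm to the map $c\psi+v\mapsto2\ell c\,e$. Therefore \eqref{eq:factor} gives
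\begin{align*}
\Lambda_{(X_s)^\eps}=|D|+R-(ABJ)(J^*T_\eps J)^{-1}(ABJ)^*\ \longrightarrow\ |D|-\frac{4\ell^2}\kappa\langle\cdot,e\rangle e=|D|-\beta P
\end{align*}
in norm, as claimed.
\end{proof}

\subsection{Proof of Proposition \ref{prop:plugs}}
We still have to insert the background density and to smooth.

\begin{proof}[Proof of Proposition \ref{prop:plugs}]
\emph{Step 1: The background.}
For $0<\delta<r_0$ and a bounded symmetric operator $\Lambda:Y\to Y^*$, consider the form
\begin{align}
\label{eq:outer}
Q_{\mu_*}\big(u;\{\delta\leq|\zeta|\leq r_0\}\big)+\langle\Lambda u,u\rangle_{\{|\zeta|=\delta\}} .
\end{align}
Suppose that it is coercive on the functions vanishing on $\{|\zeta|=r_0\}$, and let $\mathcal G_\delta(\Lambda)$ be obtained by eliminating them. For fixed $\delta$, this is an open condition on $\Lambda$, and $\mathcal G_\delta$ is norm continuous.

For $\Lambda=|D|$, the form \eqref{eq:outer} arises from the cap with the density $\mu_*1_{\{|\zeta|>\delta\}}\leq\mu_*$ by eliminating the inner disc. So the condition holds, and $\mathcal G_\delta(|D|)\to\Lambda_\circ$ as $\delta\to0$ by Section \ref{ssec:densities}.

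Next let $\Lambda=|D|-\beta_\delta P$ with $\beta_\delta:=\ell-\delta p'(\delta)/p(\delta)>0$. The form \eqref{eq:outer} splits according to the angular projections $P$ and $1-P$. On the range of $1-P$ it agrees with the previous form. On the range of $P$ we write $u=b(r)p(r)e(\theta)$. Since $p(r)e(\theta)$ solves \eqref{eq:background}, an integration by parts turns \eqref{eq:outer} into
\begin{align*}
\pi\int_\delta^{r_0}p^2(b')^2r\,dr+\pi r_0p'(r_0)p(r_0)b(r_0)^2 .
\end{align*}
Here the terms at $r=\delta$ cancel by the choice of $\beta_\delta$. Thus the coercivity condition holds again, and for a given outer trace the minimum is attained by a constant $b$. We obtain
\begin{align*}
\mathcal G_\delta(|D|-\beta_\delta P)=\mathcal G_\delta(|D|)(1-P)+\frac{r_0p'(r_0)}{p(r_0)}P\ \longrightarrow\ \Lambda_\bullet\quad\text{as }\delta\to0 .
\end{align*}
Fix $\delta$ such that the errors in both limits are smaller than $\eta/3$.

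\emph{Step 2: Filling the annulus.}
To construct $X_\bullet$, attach to $\{|\zeta|=\delta\}$ a plug from Proposition \ref{prop:channel} with $\beta=\beta_\delta$. To construct $X_\circ$, choose a conformal chart $\xi$ in the interior of $\Sigma$ whose range contains $\overline\DD$. Let $X=\Sigma\setminus\{|\xi|<1\}$, with zero density and the collar coordinate $1/\xi$, and attach $X^\eps$ to $\{|\zeta|=\delta\}$. Adding annuli to $X$ only shrinks the removed disc. After rescaling $\xi$, the resulting surface therefore has the form stated in (ii).

By Proposition \ref{prop:channel}, Lemma \ref{lem:hide} and the continuity of $\mathcal G_\delta$, we can arrange that both plugs are nondegenerate, that their indices are $\ell$ and $0$, and that their Dirichlet-to-Neumann maps are within $2\eta/3$ of $\Lambda_\bullet$ and $\Lambda_\circ$.

\emph{Step 3: Smoothing.}
Both densities are bounded and nonnegative, and they equal $\mu_*$ near $\{|\zeta|=r_0\}$. They can thus be approximated in $L^2$ by densities satisfying (iii). By Section \ref{ssec:densities}, a sufficiently good approximation preserves nondegeneracy and the index, and it changes the Dirichlet-to-Neumann map by less than $\eta/3$.
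\end{proof}

\section{High multiplicities for planar domains}
\label{sec:planar}

We now apply Proposition \ref{prop:main} with $\Sigma=\overline\DD$ and replace the density by many small holes. For $w\in W$, write $\mu+w=\rho_w\,dx\,dy$. Lemma \ref{lem:stability} applies to $q_0=Q_\mu$ and $q_0+L(w)=Q_{\mu+w}$. We fix a small $a>0$ as in that lemma and consider only $|w|\leq a$. For small $h>0$ let
\begin{align*}
\mathcal L_h:=\{x\in h\Z^2:\ |x|<1-h\},\qquad U_x:=\{y\in\R^2:\ |y-x|<h/4\}.
\end{align*}
Given radii $0<r_x\leq h/8$, we set $\eps_x:=4r_x/h$ and
\begin{align*}
\Omega_{h,w}:=\DD\setminus\bigcup_{x\in\mathcal L_h}\{y:\ |y-x|\leq r_x\}.
\end{align*}
This is a bounded, connected, smooth domain. The radii will depend continuously on $w$. All estimates below are uniform in $x$ and $w$.

\begin{proof}[Proof of Theorem \ref{thm:membrane}(ii)]
We use the Dirichlet condition on $\p\DD$, with $\ell=1$ and $N=k-1$. Fix $\lambda>0$ such that $V_w:=\lambda-\rho_w\geq1$ for all $|w|\leq a$. Define the radii by
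\begin{align*}
\frac{2\pi}{|\log\eps_x|}=h^2V_w(x).
\end{align*}

\emph{Step 1: Reduction to a fixed space.}
Equip the disc $\overline{U_x}$ and the annulus $\{r_x\leq|y-x|\leq h/4\}$ with the constant density $\lambda$, and impose the Dirichlet condition on the inner circle of the annulus. For small $h$ both are nondegenerate plugs of index zero. Let $K_x$ be the Dirichlet-to-Neumann map of the annulus minus that of the disc. It is a Fourier multiplier with an even symbol $K_x(n)$. It is norm continuous in $r_x$, as one sees by pulling back to a fixed annulus. On $H^1_0(\DD)$ define
\begin{align*}
\tilde q_w(u):=\int_\DD\big(|\nabla u|^2-\lambda u^2\big)+\sum_{x\in\mathcal L_h}\langle K_xu,u\rangle_{\p U_x}.
\end{align*}
Eliminating the discs $U_x$ from $\tilde q_w$ gives the same form as eliminating the annuli from $\int(|\nabla u|^2-\lambda u^2)$ on $H^1_0(\Omega_{h,w})$. So these two forms have the same index and nullity.

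\emph{Step 2: The symbol of $K_x$.}
In either plug, let $v_f$ be the harmonic function with outer trace $f$. In the annulus we require $v_f$ to vanish on the inner circle, and we extend it by zero. We have $\|v_f\|_{L^2(U_x)}\lesssim h\|f\|_Y$, and $\|v\|_{L^2}\lesssim h\|\nabla v\|_{L^2}$ for $v\in H^1_0(U_x)$. Minimizing over $v_f+v$, where $v$ vanishes on the boundary of the plug, we see that the Dirichlet-to-Neumann form of either plug equals
\begin{align*}
\int_{U_x}|\nabla v_f|^2-\lambda\int_{U_x}v_f^2+O\big(h^4\|f\|_Y^2\big).
\end{align*}
By \eqref{eq:annulus} with $\tilde f=0$, the first terms for the two plugs differ by $\langle Rf,f\rangle$, where $\eps=\eps_x$. Hence \eqref{eq:high} yields
\begin{align*}
|K_x(n)|\lesssim(\eps_x^2+h^2)|n|\lesssim h^2|n|\qquad(n\neq0).
\end{align*}
For $f=1$ we have $v_f=1$ in the disc. In the annulus, $0\leq v_f\leq 1$ and
\begin{align*}
1-v_f(y)\leq\frac{1}{|\log\eps_x|}\log\frac{h}{4|y-x|}\qquad\text{for }y\in U_x .
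\end{align*}
The second terms therefore differ by $O(h^2/|\log\eps_x|)=O(h^4)$. This gives
\begin{align*}
2\pi K_x(0)=\frac{2\pi}{|\log\eps_x|}+O(h^4)=h^2V_w(x)+O(h^4).
\end{align*}

\emph{Step 3: Conclusion.}
By Lemma \ref{lem:average} and $\lambda-V_w=\rho_w$, we have $\|\tilde q_w-Q_{\mu+w}\|\lesssim h^{1/2}$. For small $h$, Lemma \ref{lem:stability} provides $w$ such that $\tilde q_w$ has index $k-1$ and nullity $k$. By Step 1, the domain $\Omega_{h,w}$ has exactly $k-1$ Dirichlet eigenvalues below $\lambda$, and $\lambda$ has multiplicity $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Steklov}]
We use the Neumann condition on $\p\DD$, with $\ell=2$ and $N=\lfloor k/2\rfloor-1$. We take $a$ so small that $\rho_w$ is uniformly positive. Set
\begin{align*}
\sigma:=h^{1/2},\qquad s_x:=\frac{h^2\rho_w(x)}{2\pi},\qquad r_x:=\frac{s_x}{\sigma}.
\end{align*}
Then $\eps_x$ is comparable to $h^{1/2}$. The index and the nullity of the form
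\begin{align}
\label{eq:Steklov}
\int_{\Omega_{h,w}}|\nabla u|^2-\sigma\int_{\p\Omega_{h,w}}u^2,\qquad u\in H^1(\Omega_{h,w}),
\end{align}
count the Steklov eigenvalues below $\sigma$ and equal to $\sigma$, respectively.

After scaling, the annulus $\{r_x\leq|y-x|\leq h/4\}$ contributes the form from Lemma \ref{lem:factor} with $\eps=\eps_x$ and $\Lambda=-s_x\operatorname{Id}$. Since $s_x|\log\eps_x|\to0$, the multiplier $T_\eps=|D|+R-s_x$ is coercive for small $h$. By \eqref{eq:factor} and \eqref{eq:high}, the symbol of $K_x:=\Lambda^{\eps}-|D|$ satisfies
\begin{align*}
K_x(0)=-\frac{s_x}{1-s_x|\log\eps_x|},\qquad|K_x(n)|\lesssim\eps_x^2|n|\lesssim h|n|\quad(n\neq0).
\end{align*}
As in the previous proof, \eqref{eq:Steklov} has the same index and nullity as
\begin{align*}
\tilde q_w(u):=\int_\DD|\nabla u|^2+\sum_{x\in\mathcal L_h}\langle K_xu,u\rangle_{\p U_x}-\sigma\int_{\p\DD}u^2,\qquad u\in H^1(\DD).
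\end{align*}
This family is norm continuous in $w$. By Lemma \ref{lem:average} with $V=-\rho_w$ and by the trace theorem, $\|\tilde q_w-Q_{\mu+w}\|\lesssim h^{1/2}$. For small $h$, Lemma \ref{lem:stability} provides $w$ such that \eqref{eq:Steklov} has index $2N+1$ and nullity $N+3$. Since $k\in\{2N+2,2N+3\}$, we obtain $\sigma_k=\sigma$, with multiplicity $\lfloor k/2\rfloor+2$.
\end{proof}

\appendix

\section{An averaging estimate for perforated domains}

The estimate below is an elementary form of the homogenization results in \cite{RT75,CM82,GHL21}. We use the notation of Section \ref{sec:planar}.

\begin{lemma}
\label{lem:average}
Let $V\in C^1(\overline\DD)$, $\eta>0$ and $0<h<\frac12$. For $x\in\mathcal L_h$, let $K_x$ be a Fourier multiplier whose real, even symbol satisfies
\begin{align*}
|2\pi K_x(0)-h^2V(x)|\leq\eta h^2,\qquad|K_x(n)|\leq\eta|n|\quad(n\neq0).
\end{align*}
Then, with an absolute implicit constant, all $u\in H^1(\DD)$ satisfy
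\begin{align*}
\Big|\sum_{x\in\mathcal L_h}\langle K_xu,u\rangle_{\p U_x}-\int_\DD Vu^2\Big|\lesssim\big(\eta+h^{1/2}\|V\|_{C^1}\big)\|u\|_{H^1(\DD)}^2 .
\end{align*}
\end{lemma}

\begin{proof}
By Dirichlet's principle, $\langle|D|u,u\rangle_{\p U_x}\leq\int_{U_x}|\nabla u|^2$. So the nonzero frequencies contribute at most $\eta\|\nabla u\|_{L^2}^2$ in absolute value.

Let $\bar u_x$ be the mean of $u$ on $\p U_x$. The zero frequencies contribute $\sum_x2\pi K_x(0)\bar u_x^2$. The squares $S_x:=x+(-\frac h2,\frac h2)^2$ are disjoint and contained in $\DD$. The scaled Poincar\'e and trace inequalities give
\begin{align*}
\|u-\bar u_x\|_{L^2(S_x)}\lesssim h\|\nabla u\|_{L^2(S_x)} .
\end{align*}
In particular, $\sum_xh^2\bar u_x^2\lesssim\|u\|_{H^1}^2$. Replacing $2\pi K_x(0)$ by $h^2V(x)$ thus costs $O(\eta)\|u\|_{H^1}^2$ in total. Replacing each $h^2V(x)\bar u_x^2$ by $\int_{S_x}Vu^2$ costs $O(h)\|V\|_{C^1}\|u\|_{H^1}^2$ in total. Finally, the part of $\DD$ not covered by the squares has area $O(h)$. By H\"older's inequality and $H^1\subset L^4$, it contributes $O(h^{1/2})\|V\|_{L^\infty}\|u\|_{H^1}^2$.
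\end{proof}

\end{document}
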